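\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\def\eps{\varepsilon}\def\i{\mathrm{i}}\def\d{\mathrm{d}}\def\e{\mathrm{e}}
\def\ee{\mathbb{E}}\def\pp{\mathbb{P}}\def\rr{\mathbb{R}}\def\cc{\mathbb{C}}
\def\D{\mathcal{D}}\def\cH{\mathcal{H}}\def\cL{\mathcal{L}}\def\cR{\mathcal{R}}
\def\T{\mathsf{T}}\def\sM{\mathsf{M}}\def\fq{\mathfrak{q}}\def\HS{\mathrm{HS}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\rank}{rank}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{\bf Fixed energy universality of degenerate Dyson Brownian motion\\ and of the Sachdev--Ye--Kitaev model}
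\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study matrix Brownian motion confined to a linear subspace whose dimension may be far smaller than the size $N$ of the matrices. We prove that its local eigenvalue statistics at a fixed energy are those of the GOE, GUE or GSE, provided certain moment bounds hold at the spectral resolution $(\log N)^{-C}$. As a consequence we prove the random matrix conjecture for the Sachdev--Ye--Kitaev model of $n$ Majorana fermions, including its dependence on $n$ modulo $8$, for all interaction orders $q\in4\mathbb Z$ with $C\sqrt{n\log n}\le q\le n/2$. Up to the logarithm, the lower bound on $q$ is the threshold for the semicircle law. The proof is a renormalization argument which uses the same couplings at every scale.
\end{abstract}

\tableofcontents

\section{Introduction}

Wigner proposed that the energy levels of a complicated quantum system are locally distributed like the eigenvalues of a Gaussian matrix of the same symmetry type. For matrices with independent entries this is now a theorem. Its dynamical proof \cite{EY} has three parts: a local law, the relaxation of Dyson Brownian motion (DBM), and a comparison argument. Landon, Sosoe and Yau \cite{LSY}, building on \cite{BEYY}, established the relaxation step at fixed energy for general initial data. They showed that adding a GOE or GUE matrix of variance $t\ge N^{-1+c}$ to a matrix with a sufficiently regular density of states produces universal local statistics. Their theorem applies to ensembles which are, or can be compared with, ensembles having such a component; see for example \cite{EKS}.

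Many-body Hamiltonians are not of this kind. The GOE has of order $N^2$ independent parameters, whereas an interacting system has far fewer couplings than energy levels. The standard test case is the Sachdev--Ye--Kitaev (SYK) model \cite{SY,Kit}, in which $n$ Majorana fermions interact $q$ at a time. It has $\binom nq$ couplings and $N=2^{n/2-1}$ levels in each parity sector. For $q=o(n)$ the number of couplings is therefore $N^{o(1)}$. When $q$ is a multiple of $4$, the local statistics are conjectured to be those of the GOE for $n\equiv0$, the GUE for $n\equiv2,6$ and the GSE for $n\equiv4$ modulo $8$ \cite{YLX,GV,Cot}.

The global density of states is Gaussian for $q\ll\sqrt n$ and semicircular for $q\gg\sqrt n$. This was proved by Erd\H{o}s and Schr\"oder \cite{ES} for quantum spin glasses and by Feng, Tian and Wei \cite{FTW} for the SYK model. For $q\ll\sqrt n$, Benigni and Cipolloni \cite{BC} recently obtained a local law on scales polynomial in $1/n$. The spectral edge and the eigenvectors are treated in \cite{He1,He2}. The level spacing is exponentially small in $n$, and these results do not reach it. Neither does the theory of Gaussian matrices with general covariance in \cite{BBH}. We know of no published proof of the conjecture for any choice of $q$.

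In this paper we prove the conjecture, at every fixed bulk energy, for $C\sqrt{n\log n}\le q\le n/2$. We deduce it from a general theorem on DBM whose noise is confined to a subspace. The hypotheses of that theorem concern only the resolution $(\log N)^{-C}$, where the moment method is available, and its conclusion concerns the resolution $1/N$. The case of fixed $q$ and the double-scaled case $q\asymp\sqrt n$ remain open.

Our proof cannot add a GUE component, since there would be no way to remove it. Instead we show that the given noise acts like the GUE on each scale in turn. The difference between the two noises is measured by a hierarchy of diagrams. Because the number of scales is unbounded, this hierarchy has to be closed, and the main new step is an inequality which bounds all large diagrams by those of size $\log N$.

Several ingredients come from earlier work. We identify the limit by the loop equation criterion of Bourgade and Huang \cite{BH}, as was done for regular graphs in \cite{HHW} and for polynomials in Wigner matrices in \cite{GHW}. We follow resolvents along characteristics as in \cite{HL,SW}. The evolution of traces of resolvent chains is modelled on the loop hierarchy of Yau and Yin \cite{YY}, and our normalization is the $\sqrt\eta$ rule of Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES}. The initial estimate combines the chord diagrams of \cite{ES,FTW} with Chebyshev polynomials, used as in \cite{FS}.

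\subsection{Overview}

Section \ref{sec:model} contains the model and the main results. Section \ref{sec:diag} introduces the diagrams and proves deterministic estimates for them. The renormalization flow is analyzed in Section \ref{sec:flow}, and the loop equations are derived in Section \ref{sec:loop}. In Section \ref{sec:syk} we verify the hypotheses of the general theorem for the SYK model. Appendix \ref{app} contains a Gaussian tail estimate.

\section{Model}\label{sec:model}

Let $\kappa=1,0,-1$ correspond to $\beta=1,2,4$. If $\kappa\ne0$, fix an $N\times N$ unitary $\mathsf C$ with $\mathsf C^t=\kappa\mathsf C$ and put $X^\T=\mathsf CX^t\mathsf C^{-1}$. Let $\cH$ be the real space of Hermitian $N\times N$ matrices, subject to $X^\T=X$ if $\kappa\ne0$. For $\beta=4$ the eigenvalues of a matrix in $\cH$ come in equal pairs, and we list each pair once. We write $\lambda_1,\dots,\lambda_{N_\beta}$ for the resulting list, so $N_1=N_2=N$ and $N_4=N/2$. The Gaussian ensemble of the class is the centered Gaussian matrix $W\in\cH$ with
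\begin{equation}\label{wick}
\ee\Tr WXWZ=\frac{\Tr X\Tr Z+\kappa\Tr X^\T Z}{N},\qquad
\ee\Tr WX\Tr WZ=\frac{\Tr XZ+|\kappa|\Tr X^\T Z}{N}.
\end{equation}

Let $A_1,\dots,A_K\in\cH$ be deterministic and let $g_a(t)$ be independent standard Brownian motions. We consider
\begin{equation}
H_t=\sum_{a=1}^Kg_a(t)A_a,\qquad H=H_1,\qquad G(z)=(H-z)^{-1},
\end{equation}
and write $\av X=N^{-1}\Tr X$. Choose $W_i\in\cH$ with $\sum_iW_i\otimes W_i=\ee\,W\otimes W$. Let $(X_\alpha)$ be the family consisting of the $A_a$, with sign $\sigma_\alpha=1$, and the $W_i$, with sign $\sigma_\alpha=-1$. Then $\sum_\alpha\sigma_\alpha X_\alpha\otimes X_\alpha$ is the difference of the covariances of $H$ and $W$.

\begin{defn}\label{def:reg}
Fix $D>0$ and put $\eps=(\log N)^{-D}$. Let $E\in\rr$ and $m\in\cc$ be bounded, with $\rho:=\Im m$ bounded below by a positive constant; both may depend on $N$. We say that $H$ is $(E,m,D)$-regular if the following hold, where all spectral parameters range over $|\Re z-E|\le\eps$, $\eps^{10}/4\le|\Im z|\le2\eps$.
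\begin{enumerate}
\item[(i)] $\|\sum_aA_a^2\|\le2$, and $\|\sum_au_aA_a\|\le\eps^{30}$ for all unit vectors $u\in\rr^K$.
\item[(ii)] $\ee|\av{G(z)}-m|^2\le\eps^{3/2}$ when $\Im z>0$.
\item[(iii)] Let $L\le2(\log N)^2$. If $\Pi$ is a product of $V$ traces of the form $\av{X_\alpha G(z)X_{\alpha'}G(z')\cdots}$, each containing at least one factor $XG$, and each of the indices $\alpha_1,\dots,\alpha_L$ occurs exactly twice in $\Pi$, then
\[
\Big|\sum_{\alpha_1,\dots,\alpha_L}\sigma_{\alpha_1}\cdots\sigma_{\alpha_L}\,\ee\,\Pi\Big|\le\eps^{10V-5L}.
\]
\end{enumerate}
\end{defn}

\subsection{Fixed energy universality}

We normalize $\mathrm{Sine}_\beta$, the bulk limit of the Gaussian ensemble, to have intensity $1/\pi$. We say that a point process $\sum_i\delta_{x_i}$ converges to $\mathrm{Sine}_\beta$ if it converges in distribution for the vague topology and its correlation functions converge. The latter means that $\ee\sum O(x_{i_1},\dots,x_{i_k})$, summed over distinct indices, converges to the same quantity for $\mathrm{Sine}_\beta$ for every $k$ and $O\in C_c(\rr^k)$.

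\begin{thm}\label{thm:gen}
There is an absolute constant $D_0$ with the following property. If $D\ge D_0$ and $H$ is $(E,m,D)$-regular, then $\sum_i\delta_{N_\beta\rho(\lambda_i-E)}$ converges to $\mathrm{Sine}_\beta$ as $N\to\infty$.
\end{thm}

Let $n$ be even and let $\gamma_1,\dots,\gamma_n$ be anticommuting Hermitian unitaries on $\cc^{2^{n/2}}$. For $I=\{i_1<\dots<i_k\}$ put $\Psi_I=\i^{\binom k2}\gamma_{i_1}\cdots\gamma_{i_k}$. For even $|I|$ these operators preserve the two eigenspaces of $\Psi_{\{1,\dots,n\}}$. We restrict them to either eigenspace, which has dimension $N=2^{n/2-1}$. The SYK Hamiltonian is
\begin{equation}\label{syk}
H_{\mathrm{SYK}}=\binom nq^{-1/2}\sum_{|I|=q}g_I\Psi_I,
\end{equation}
where the $g_I$ are independent standard Gaussians. Let $\rho_{\mathrm{sc}}(E)=\sqrt{4-E^2}/(2\pi)$. Our main result is the following.

\begin{thm}\label{thm:syk}
There is an absolute constant $C_0$ with the following property. Let $n\to\infty$ in a fixed even residue class modulo $8$, and let $q=q(n)$ be a multiple of $4$ with
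\begin{equation}\label{range}
C_0\sqrt{n\log n}\le q\le n/2 .
\end{equation}
Put $\beta=1$ if $n\equiv0$, $\beta=2$ if $n\equiv2,6$, and $\beta=4$ if $n\equiv4$. Then for every $E\in(-2,2)$ the process $\sum_i\delta_{\pi N_\beta\rho_{\mathrm{sc}}(E)(\lambda_i-E)}$ of eigenvalues of $H_{\mathrm{SYK}}$ converges to $\mathrm{Sine}_\beta$.
\end{thm}

\subsection{Further results}

The quantum spin glass of \cite{ES} acts on $n$ qubits. It is the sum of all tensor products of Pauli matrices with exactly $q$ non-identity factors, with i.i.d.\ centered Gaussian coefficients of total variance one.

\begin{thm}\label{thm:spin}
For even $q$ satisfying \eqref{range}, the conclusion of Theorem \ref{thm:syk} holds for the quantum spin glass, with $N=2^n$, with $\beta=1$ for even $n$, and with $\beta=4$ for odd $n$.
\end{thm}

\subsection{The loop equation criterion}

We use the following special case of \cite[Theorem 1.9]{BH}.

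\begin{thm}[Bourgade--Huang]\label{thm:BH}
Let $\beta>0$ be rational. Let $s(w)=c_N+\sum_i(x_i-w)^{-1}$, where $c_N$ is a real constant and $(x_i)$ is a random configuration of at most $N$ real points. Suppose that for every $p\ge1$, uniformly for $w_1,\dots,w_p$ in compact subsets of $\cc\setminus\rr$,
\begin{multline}\label{BH}
\ee\Big[\Big(\frac{2-\beta}\beta s'(w_1)+s(w_1)^2+1\Big)\prod_{j=2}^ps(w_j)
+\frac2\beta\sum_{j=2}^p\partial_{w_j}\frac{s(w_1)-s(w_j)}{w_1-w_j}\prod_{l\ne1,j}s(w_l)\Big]\\
=o(1)\,\ee\,\cR^{p+1},\qquad \cR:=1+\max_j|s(w_j)| .
\end{multline}
Then $\sum_i\delta_{x_i}$ converges in distribution to $\mathrm{Sine}_\beta$.
\end{thm}

\subsection{Proof strategy}

\begin{enumerate}
\item {\bf Diagrams.} The noise added during the last time interval of length $\eta$ acts on the spectral scale $\eta$. On this scale we compare it with $W$ through products of traces in which the difference of the covariances is inserted $L$ times. We aim for a gain of almost $\eps$ per insertion.
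\item {\bf Closure.} The evolution of a diagram involves larger diagrams. Cutting a large diagram into blocks, we bound it by diagrams of size $\log N$, with the weaker gain $\eps^c$ per insertion.
\item {\bf Contraction.} Traces with three or more insertions contract under the flow, and a bounded number of steps restores the gain. Traces with at most two insertions are controlled separately. One of them, the mean velocity of the levels, grows, and we remove it by moving the energy with the spectrum.
\item {\bf Fixed energy.} When $N\eta$ is a small power of $1/\eps$, Gaussian integration by parts gives \eqref{BH}. The vector field is chosen almost orthogonal to the mean velocity, so no average over the energy is needed.
\item {\bf Initial estimate.} For the SYK model we bound the weight of a chord diagram through the rank of its crossing matrix over $\mathbb F_2$.
\end{enumerate}

\subsection{Notation}

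The proof of Theorem \ref{thm:gen} involves small constants $b$ and $a$ and the large constant $D$, chosen in this order. We put $\xi=\eps^{-a}$. The letter $\Lambda$ denotes a quantity $(\log N)^C$ which may change from line to line, with $C$ independent of $D$. Hence $\Lambda$ is smaller than any of the fixed powers of $1/\eps$ that occur. Constants $c,C$ in exponents of $\eps$ and $\xi$ depend at most on $b$. A \emph{combination of mass $A$} is an integral against a complex measure of total variation at most $A$.

An event holds \emph{with overwhelming probability} if its complement has probability at most $\exp(-c(\log N)^{10})$. We use the bound $\pp(\|\sum_ig_iZ_i\|\ge x)\le2N\exp(-x^2/(2\|\sum_iZ_i^2\|))$ for Hermitian $Z_i$ and standard Gaussians $g_i$ \cite{Tro}. In particular $\|H_t-H_s\|\le\Lambda|t-s|^{1/2}$ with overwhelming probability.

\section{Diagrams}\label{sec:diag}

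\subsection{Definitions}

A \emph{frame} is a triple $(Y,\eta,v)$ with $Y\in\cH$, $\|Y\|\le1/\eps$, $v\in\rr^K$, $|v|\le\eps^{30}$, $\eta\le\eps^{10}$ and $M:=N\eta\ge\eps^{-1/20}$. Given a frame, put
\[
R(z)=\eta(Y-z)^{-1},\qquad \tr=M^{-1}\Tr,\qquad B_\alpha=\eta^{-1/2}(X_\alpha-v_\alpha),
\]
where $v_\alpha=0$ for the indices of negative sign. We call $B_\alpha$ a \emph{vertex}, and write $B(u)=\sum_{a\le K}u_aB_a$. Spectral parameters lie in
\[
\D(\lambda)=\{z:\operatorname{dist}(z,\pm\i[\eta,\eta+\eps])\le\lambda\eta\},
\]
with $\lambda=1/2$ unless stated otherwise. Let $m_z=m$ if $\Im z>0$ and $m_z=\bar m$ otherwise. A \emph{loop} is one of the following expressions, listed with its \emph{dimension} $\Delta$.
\begin{itemize}
\item A $k$-loop $\tr B_{\alpha_1}R(z_1)\cdots B_{\alpha_k}R(z_k)$ with $k\ge2$. Here $\Delta=k/2-1$.
\item A tadpole $\tr B_\alpha R(z)R(z')$ with $z,z'$ in the same half plane. Here $\Delta=1/2$.
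\item The velocity $\omega_\alpha=\tr B_\alpha\Im R(\i\eta)=\tr B_\alpha R(\i\eta)R(-\i\eta)$. Here $\Delta=-1/2$.
\item An empty loop $\tr R(z)-m_z$. Here $\Delta=0$.
\end{itemize}
In each case $\eta^\Delta$ is the explicit power of $\eta$ that appears when the loop is written in terms of $\av\cdot$ and $(Y-z)^{-1}$; for the velocity we use the first expression.

A \emph{diagram} $F$ is a product of loops in which some vertices are grouped into pairs, called \emph{chords}. The two vertices of a chord carry the same index $\alpha$, which is summed with the sign $\sigma_\alpha$. The other vertices are \emph{legs}. Thus $F$ is a tensor in the indices of its legs, and $\|F\|$ is its Euclidean norm. A diagram without legs is \emph{closed}. The size $|F|$ is the number of vertices plus the number of loops, and will never exceed $(\log N)^4$. The dimension $\Delta(F)$ is the sum of the dimensions of the loops. Complex conjugates and products of diagrams are diagrams.

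\begin{defn}
A frame is $(\delta,\theta,S)$-good if every empty loop has modulus at most $\theta$, and every closed diagram with $L\le S$ chords and no empty loops has modulus at most $\delta^L$. It is centered if $v_a=\av{A_aP}$, where $P=\Im R(\i\eta)/\av{\Im R(\i\eta)}$. Equivalently, $\omega_a=0$ for $a\le K$.
\end{defn}

By Definition \ref{def:reg}(i), the centered choice of $v$ satisfies $|v|\le\eps^{30}$.

\begin{lem}\label{lem:red}
Let $\lambda\le3/5$ and $h=(\log N)^{-5}$. Consider $\tr$ of a cyclic word in $k$ vertices, no two adjacent, and $d$ resolvents with parameters in $\D(\lambda)$, where $d\ge2$ if $k=1$. It is a combination of mass $\Lambda^{d-k+1}$ of loops with the same vertices and parameters in $\D(\lambda+h)$, and of the constant $1$ if $k=0$. The constant is absent if $d\ge2$ and all parameters lie in one half plane.
\end{lem}
\begin{proof}
A product of $j$ resolvents from one half plane is an average of $R(\zeta)^j$ over the convex hull of the parameters. By Cauchy's formula, $R(\zeta)^j$ is a combination of mass $h^{1-j}$ of single resolvents, and its coefficients sum to zero if $j\ge2$. For $\Im z>0>\Im z'$ we use $R(z)R(z')=\eta(R(z)-R(z'))/(z-z')$. When $k=1$ we stop at two resolvents. If they lie in opposite half planes, we then use
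\begin{equation}\label{mixed}
R(z)R(z')=\frac{(z-\i\eta)R(z)R(\i\eta)+2\i\eta\Im R(\i\eta)-(z'+\i\eta)R(-\i\eta)R(z')}{z-z'},
\end{equation}
whose coefficients are bounded.
\end{proof}

In the rest of this section we fix $b>0$ and assume that
\begin{equation}\label{stand}
\text{the frame is $(\delta,\theta,S)$-good},\qquad \eps^{10}\le\delta,\theta\le\eps^b,\qquad S\ge\log N.
\end{equation}
Put $r=\lceil\log M/\log(1/\eps)\rceil$. Then $r=o(\log N)$ and $\eps^{-r/21}\le M\le\eps^{-r}$.

\subsection{A priori bounds}

Let $w\ge0$ be defined by $w^2=\sum_y\Im R(\i y)$, where $y$ runs over the numbers $\eta,2\eta,4\eta,\dots$ not exceeding $\eps$. Let $\bar w=w+(\eta/\eps)^{1/2}$. The spectral theorem and \eqref{stand} give, for $z\in\D(3/4)$,
\begin{equation}\label{w}
|R(z)|\le C\bar w^2\le\eps^{-5}w^2,\qquad\|w\|^2\le2,\qquad\tr w^2\le\Lambda.
\end{equation}

\begin{lem}\label{lem:apriori}
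There is $c>0$ with the following property. Replace $Y$ by $Y+\eta B(u)$ in all resolvents, where $u\in\cc^K$ and $|u|\le\eps^{-c}$. Then every diagram with parameters in $\D(3/4)$ is holomorphic in $u$ and has norm at most $\eps^{-C|F|}$.
\end{lem}
\begin{proof}
Let $C_\alpha=wB_\alpha w$ and $p=\lceil4r/b\rceil$. The map $\mathcal T(Z)=\sum\sigma_\alpha C_\alpha ZC_\alpha$ is self-adjoint on Hilbert--Schmidt space. The trace of $\mathcal T^{2p}$ is $M^2$ times a combination of mass $\Lambda^p$ of closed diagrams with two loops and $2p$ chords. Hence $\|\mathcal T\|\le\Lambda\delta M^{1/p}\le\eps^{b/2}$. For unit vectors $x,y$ we deduce from \eqref{wick} that
\[
\sum_{a\le K}|x^*C_ay|^2=x^*\mathcal T(yy^*)x+\eta^{-1}\ee|x^*wWwy|^2\le\eps^{b/2}+8/M .
\]
Since $\|B(u)\|\le4\eps^{30}\eta^{-1/2}|u|$, it follows that $\|\bar wB(u)\bar w\|\le\eps^{2c}|u|$. By \eqref{w} and a Neumann series, each perturbed resolvent has the form $wQw$ with $\|Q\|\le\eps^{-6}$.

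The same trace argument gives $\|\sum\sigma_\alpha C_\alpha^2\|\le1$. With \eqref{wick} and \eqref{w} we obtain $\|\sum_\alpha C_\alpha^2\|+\tr\sum_\alpha C_\alpha^2\le\Lambda$. Write each chord as a difference of two Gaussian expectations. Compute $\|F\|$ as an $L^2$ norm by contracting the legs with independent Gaussian vectors. Each $C_\alpha$ is then replaced by a Gaussian matrix $\Gamma$ for which $\|\Gamma\|$ and $(\tr\Gamma^2)^{1/2}$ have $L^j$ norm at most $\Lambda\sqrt j$. In each nonempty loop we bound two factors, of the form $\Gamma$ or $w^2$, in Hilbert--Schmidt norm and the others in operator norm. Empty loops are bounded using $\tr w^2\le\Lambda$. H\"older's inequality completes the proof.
\end{proof}

Write the parameters of a diagram as $z_j=z_j^0+\zeta\eta d_j$, with $z_j^0\in\D(0)$ and $|d_j|\le1$, and apply the three circles theorem in $\zeta$. By Lemma \ref{lem:apriori}, a bound $\|F\|\le A$ on $\D(1/2)$ with $A\ge\eps^{20|F|}$ implies $\|F\|\le2^{|F|}A$ on $\D(1/2+1/\log N)$. We will apply Lemma \ref{lem:red} at most $C(\log N)^2$ times in succession. All parameters therefore stay in this larger domain, and we use such bounds there without further comment.

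\subsection{Reference chords}

A \emph{reference chord} is a pair of vertices whose common index is summed, without sign, over the $W_i$ only. An unsigned sum over all $\alpha$ equals a chord plus twice a reference chord.

Reference chords can be evaluated by \eqref{wick}. Draw each loop as a disc and each reference chord as a band, which may be twisted if $\kappa\ne0$. The vertices of the reference chords divide the loops into \emph{arcs}. Each boundary circle of the resulting surface is a cyclic sequence of arcs or an untouched loop.

\begin{lem}\label{lem:ref}
Let $F$ be a product of $V$ loops whose vertices are paired by $j\le S$ chords and $k$ reference chords. Then
\begin{equation}\label{euler}
|F|\le\Lambda^{|F|}\delta^j\max M^{f-k-V}\le\Lambda^{|F|}\delta^jM^{-2(V-V_0)} .
\end{equation}
Here the maximum is over the choices of twists, $f$ is the number of boundary circles, and $V_0$ is the number of connected components of the surface.
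\end{lem}
\begin{proof}
By \eqref{wick}, each choice of twists contributes $\pm M^{f-k-V}$ times the product of $\tr$ of the words read along the boundary circles. Transposition only reverses a word, because vertices and resolvents are fixed by $\T$. Each arc begins and ends with a resolvent, so Lemma \ref{lem:red} applies and \eqref{stand} gives the first bound. The second follows from Euler's inequality $V-k+f\le2V_0$.
\end{proof}

We apply this to $\|F\|^2$, in which the legs of $F$ and $\bar F$ are joined by unsigned sums. If $F$ has $j$ chords and $k\ge1$ legs, and $2j+k\le S$, we obtain
\begin{equation}\label{open}
\|F\|\le\Lambda^{|F|}\delta^j(\delta^{k/2}+M^{-1}).
\end{equation}

\begin{lem}\label{lem:center}
The centered frame with the same $Y$ and $\eta$ is $(\Lambda(\delta+M^{-2}),\theta,S)$-good. If instead $B_\alpha$ is replaced by $B_\alpha-\av{B_\alpha P}$ for the indices of both signs, then closed diagrams with $L\le S$ chords and no empty loops are bounded by $(\Lambda\delta)^L$.
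\end{lem}
\begin{proof}
We have $\av{B_\alpha P}=\omega_\alpha/\tr\Im R(\i\eta)$, and the denominator is $\rho+O(\theta)$. The second replacement therefore moves some vertices to new velocity loops, and Lemma \ref{lem:red} proves the second claim. To obtain the centered frame we undo the replacement for the negative indices. This changes each chord by three terms, each a reference chord ending in a velocity loop. By \eqref{euler}, each such reference chord contributes $M^{-2}$.
\end{proof}

\subsection{Closure of the hierarchy}

\begin{prop}\label{prop:closure}
Under \eqref{stand} there is $c=c(b)>0$ such that $|F|\le\eps^{cL}$ for every closed diagram $F$ with $L\le(\log N)^3$ chords and no empty loops.
\end{prop}
\begin{proof}
We may assume $L>\log N$. We use integers $1\ll C_1\ll C_2\ll C_3$ depending on $b$. List the $2L$ vertices loop by loop. Cut the list into \emph{blocks} of length $\ell=C_3C_2r$, and the blocks into \emph{cells} of length $C_2r$; the last block and cell may be shorter. There are at most $3L/\ell$ blocks. Below we group the blocks into \emph{pieces}, each made of one or two blocks, and order the pieces linearly.

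\emph{Step 1: factorization.} By \eqref{w}, a resolvent between vertices of different pieces can be written as $wQw$ with $\|Q\|\le\eps^{-5}$. We give one factor $w$ to each side. A piece then consists of whole loops and at most four segments of loops. We sum the chords with both ends in the piece, and regard it as a tensor in its legs and in the matrix indices at the ends of its segments. Call such an index \emph{incoming} if it is shared with an earlier piece and \emph{outgoing} otherwise. Let $Z$ be the piece, viewed as an operator from its incoming to its outgoing indices. Then $F$ is a composition of these operators, the matrices $Q$ or $Q^t$, and diagonal sign matrices, each tensored with an identity. Dropping the factors $1/M$ of the loops that were cut, we get
\begin{equation}\label{fact}
|F|\le\eps^{-CL/\ell}\prod_Z\|Z\|_{\mathrm{op}} .
\end{equation}

\emph{Step 2: the norm of a piece.} Let $j(Z)$ be the number of chords inside the piece. If the piece is a single block, let $k(Z)$ be the number of its cells with at least $r$ incoming and $r$ outgoing legs. Otherwise put $k(Z)=0$. We claim that, with an absolute constant $C$,
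\begin{equation}\label{piece}
\|Z\|_{\mathrm{op}}\le\Lambda^\ell\,\eps^{-Cr+bj(Z)+crk(Z)} .
\end{equation}

We use $\|Z\|_{\mathrm{op}}^4\le\Tr ZZ^*ZZ^*$. The right side consists of four copies of the piece, arranged in a cycle. Each copy shares its incoming indices with one neighbor and its outgoing indices with the other. The segments are joined into unnormalized traces through at most $16$ factors $w^2$. The legs are joined by unsigned sums, which we expand into chords and reference chords. Up to a factor $M^{16}\Lambda^\ell$, we are left with expressions covered by Lemma \ref{lem:ref}, since $4\ell\le\log N$.

Fix one of them, with $k$ reference chords. Let $V'$ and $f'$ count the loops and boundary circles that meet a reference chord. Call an arc \emph{exceptional} if it contains a factor $w^2$. Any other arc lies in one copy; call it a \emph{switch} if it joins an incoming leg to an outgoing leg. Reference chords join different copies, so an arc that forms a circle by itself is exceptional. If a circle has two arcs and one is a switch, the other joins the two neighbors of a copy and so is exceptional. Give each of the $2k$ arcs the reciprocal of the number of arcs on its circle as a weight. The weights sum to $f'$, so with $s$ switches we obtain $f'\le k+8-(s-16)/6$.

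Suppose now that the piece is a block. List the legs of the first copy that belong to reference chords, and let $s'$ be the number of consecutive pairs of different types. Such a pair is joined by a switch unless its members lie on different loops or segments, which happens at most $V'+2$ times. Hence $f'-k-V'\le13-s'/6$. This also holds for a piece of two blocks if we put $s'=0$. A cell counted by $k(Z)$ either contributes to $s'$ or contains $r$ legs that belong to ordinary chords. By \eqref{euler} it gives a factor $\max(M^{-1/6},\delta^r)\le\eps^{4cr}$. The chords inside the four copies give $\delta^{4j(Z)}$. Since $M\le\eps^{-r}$, this proves \eqref{piece}.

\emph{Step 3: choice of the pieces.} Call a pair of blocks, possibly equal, \emph{heavy} if at least $C_1r$ chords join them.

Suppose first that at least $L/2$ chords join heavy pairs. Each block lies in at most $\ell/(C_1r)$ heavy pairs. By greedy coloring, the heavy pairs split into at most $2\ell/(C_1r)$ families of disjoint pairs. One family contains at least $C_1rL/(4\ell)$ chords. We take its pairs and the remaining blocks as pieces. Then \eqref{fact} and \eqref{piece} give $|F|\le\Lambda^L\eps^{(bC_1/4-C)rL/\ell}$. For large $C_1$ this proves the claim, since $r/\ell$ is a constant.

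Otherwise at least $L$ vertices belong to chords joining pairs that are not heavy. Then at least $L/(4C_2r)$ cells contain $C_2r/4$ or more such vertices. Take the blocks as pieces and order them by independent uniform labels in $[0,1]$. In one of these cells, at most $2C_1r$ of these vertices have their partner in the same block, and at most $C_1r$ have it in any other given block. Condition on the label of the block containing the cell, and suppose it lies in $[1/4,3/4]$. Among these vertices, the numbers of incoming and outgoing legs both have mean at least $C_2r/20$ and variance at most $C_1C_2r^2$. For large $C_2$, both numbers exceed $r$ with conditional probability at least $1/2$. Some ordering therefore has $\sum_Zk(Z)\ge L/(16C_2r)$. Then $|F|\le\Lambda^L\eps^{(cC_3/16-C)rL/\ell}$, which proves the claim for large $C_3$.
\end{proof}

\section{Renormalization flow}\label{sec:flow}

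\subsection{Evolution of diagrams}

Start from a deterministic frame $(Y,\eta,v)$, keep $v$ fixed, and put
\begin{equation}\label{flow}
Y_t=Y+\sum_ag_a(t)(A_a-v_a)+t\Re m,\qquad\eta_t=\eta-\rho t,\qquad z_t=z-\i t\Im m_z .
\end{equation}
We run this flow until the time $\tau$ at which $\eta_\tau=\eta/\xi$. Write $F(t)$ for a diagram evaluated in $(Y_t,\eta_t,v)$ with parameters $z_t$. If the parameters lie in $\D(\lambda)$ at some time, they do so at all earlier times.

\begin{lem}\label{lem:ito}
With $\Delta=\Delta(F)$ we have
\begin{equation}\label{ito}
\d(\eta_t^{-\Delta}F)=\eta_t^{-\Delta}\big(\eta_t^{-1}\cL F\,\d t+\eta_t^{-1/2}\nabla F\cdot\d g\big).
\end{equation}
Here $\nabla F$ is a combination of mass $\Lambda$ of diagrams with one more leg. The drift $\cL F$ is a combination of mass $\Lambda$ of terms obtained from $F$ by one of the following operations, each of which affects at most two loops.
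\begin{enumerate}
\item[(0)] A $k$-loop is split into two nonempty loops.
\item[(1)] A chord is added.
\item[(2)] A factor $1/M$ is gained, and one loop is reordered or two loops are joined.
\item[(3)] An empty loop is added.
\end{enumerate}
\end{lem}
\begin{proof}
Differentiating in $g_a$ replaces one factor $R$ by $-\eta^{-1/2}RB_aR$. The It\^o term inserts two vertices and sums over $a\le K$. This sum is a chord, which gives (1), plus a reference chord, which we evaluate by \eqref{wick}. A reference chord joining two loops carries a factor $M^{-2}$, and a twisted one within a loop carries $M^{-1}$. These give (2).

An untwisted reference chord within a loop cuts it into two traces. If both contain vertices we get (0). Otherwise there are two cases. If the two new vertices enter the same resolvent $R(z)$, the result is $\tr R(z)$ times the loop with $R(z)$ replaced by $R(z)^2$. The drifts of $Y_t$ and $z_t$ contribute $-m_z$ times the same loop, so an empty loop remains. If they enter the two resolvents of a tadpole, we get a factor $\tr R(z)R(z')$. By Lemma \ref{lem:red} this is a combination of empty loops with no constant. Both cases give (3). Finally we apply Lemma \ref{lem:red} to the modified traces.
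\end{proof}

Suppose that \eqref{stand} holds at time $t$ with probability at least $9/10$, for some exponent depending only on $b$. We view $F(t)$ as a function of the standard Gaussian vector $g(t)/\sqrt t$. Since $t/\eta_t\le C\xi$, Lemma \ref{lem:apriori} provides holomorphic extensions to balls of radius $\eps^{-c}$ when $a$ is small. We apply Lemma \ref{lem:gauss} with $r_1=(\log N)^5$ and $k=C|F|$. For any constant tensor $F_0$ with $\|F_0\|\le\eps^{-C|F|}$ we obtain, with overwhelming probability,
\begin{equation}\label{boost}
\|F(t)-F_0\|\le\Lambda^{|F|}\|F(t)-F_0\|_{L^2}+\eps^{20|F|}.
\end{equation}
Every diagram is bounded by $N^{C|F|}$ and has Lipschitz constant at most $N^{C|F|}$ in $Y$, $v$ and its parameters. Using a net of mesh $\exp(-(\log N)^4)$, we may therefore take the resulting bounds to hold simultaneously for all diagrams of size $O((\log N)^2)$.

If the same assumption holds on $[0,t]$ and $F$ has at most two vertices and one loop, then \eqref{ito}, the It\^o isometry and \eqref{boost} give, with overwhelming probability,
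\begin{equation}\label{incr}
\|F(t)-(\eta_t/\eta)^\Delta F(0)\|\le\xi^C\sup_{s\le t}\big(\|\cL F(s)\|_{L^2}+\|\nabla F(s)\|_{L^2}\big)+\eps^{20}.
\end{equation}
This remains true if legs are contracted with deterministic unit vectors.

\subsection{One step}

Call a frame \emph{tame} if every tadpole has norm at most $\eps^{3/4}$ and every $2$-loop has norm at most $\eps$, both as a tensor with two legs and when closed by a chord.

\begin{prop}\label{prop:step}
Let $b\le1/40$ and let $a$ be small in terms of $b$. Suppose that the initial frame satisfies \eqref{stand} with $(\log N)^{1.1}\le S\le(\log N)^2$, that $\|Y\|\le1/(2\eps)$, and that $M/\xi\ge\eps^{-1/20}$. Then for each $t\le\tau$, with overwhelming probability, the frame at time $t$ is $(\Lambda\delta_*,\theta_*,S/C)$-good. Here $\theta_*=\theta+\xi^C(\theta^2+\delta^{1/2}+M^{-1})$, and we may take
\begin{enumerate}
\item[(a)] $\delta_*=\xi\delta$ in general;
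\item[(b)] $\delta_*=\delta$ if the initial frame is centered and $\xi M^{-2}\le\delta$;
\item[(c)] $\delta_*=\max(\xi^{-1/60}\delta,\eps^{0.95})$ if, in addition to the assumptions of (b), the initial frame is tame, $M\ge\eps^{-2}$ and $t=\tau$.
\end{enumerate}
\end{prop}
\begin{proof}
We use a continuity argument. Assume that the following hold at each time $s\le t$.
\begin{enumerate}
\item[(B1)] With probability at least $9/10$, the frame is $(\eps^{b/2},\eps^{b/8},\log N)$-good.
\item[(B2)] The bounds defining $(\eps^{2b/3},\eps^{b/6},\log N)$-goodness hold in $L^2$.
\end{enumerate}
By \eqref{boost}, (B1) then holds with overwhelming probability and with better exponents.

\emph{Step 1: expansion.} Let $F$ be closed, with $L\le S/C$ chords and no empty loops. By \eqref{ito},
\begin{equation}\label{duh}
\ee F(t)=(\eta_t/\eta)^{\Delta(F)}F(0)+\int_0^t(\eta_t/\eta_s)^{\Delta(F)}\,\ee\,\cL F(s)\,\frac{\d s}{\eta_s}.
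\end{equation}
We iterate this identity $C'L$ times, where $1\ll C'\ll C$. Each iteration costs a factor $\Lambda$. A term of the expansion corresponds to a sequence of diagrams from $F$ to some $F'$. Suppose that it uses $j_i$ operations of type $(i)$, and put $j=j_1+j_2+j_3$. Operation (0) increases the number of nonempty loops, which never exceeds $2(L+j_1)$. Only (2) can decrease that number, and then by one. Hence $j_0\le2L+2j$. The diagram $F'$ has $L'=L+j_1$ chords and at least $j_3-2j_1-2j_2$ empty loops, and it carries a factor $M^{-j_2}$. If each new chord and each empty loop gains a fixed power of $\eps$, the total gain is therefore $\eps^{cj}$.

In the remainder we have $j\ge C'L/4$, and $F'$ is evaluated at a time $s\le t$. By Proposition \ref{prop:closure} the remainder is at most $(\Lambda\xi^C\eps^c)^{C'L}$, up to a negligible contribution from the event where (B1) fails. This is less than $\eps^{10L}$ if $a$ is small and $C'$ is large.

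\emph{Step 2: the terms at time zero.} Let $n_3$ be the number of vertices of $F'$ on $k$-loops with $k\ge3$, and let $n_\omega$ be the number of its velocity loops. Operation (0) cannot increase the first count or decrease the second. Any other operation increases the first by at most $6$ and decreases the second by at most $2$. As $k/2-1\ge k/6$ for $k\ge3$, every diagram in the sequence has dimension at least $n_3/6-n_\omega/2-2j$. The product of the scaling factors in \eqref{duh} is thus at most
\begin{equation}\label{scal}
(\eta_t/\eta)^{n_3/6}\,\xi^{n_\omega/2+2j}.
\end{equation}

Let $F''$ be $F'$ without its empty loops. Since $n_\omega\le2L'$, we have $\xi^{n_\omega/2}|F''(0)|\le(\Lambda\xi\delta)^{L'}$. If the frame is centered, a chord ending in a velocity loop is minus a reference chord. There are at least $n_\omega/2$ such chords, and by \eqref{euler} each contributes $M^{-2}$ in place of $\delta$. So in case (b),
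\begin{equation}\label{b}
\xi^{n_\omega/2}|F''(0)|\le(\Lambda\delta)^{L'}.
\end{equation}

In case (c) we also bound $|F''(0)|$ by the product of the norms of its loops, after summing the chords within each loop. The velocity has norm at most $C/M\le(\eps/\xi)^{1/2}$. Tadpoles and $2$-loops contribute at most $C\eps^{1/2}$ per vertex. By \eqref{open}, any other loop contributes at most $\Lambda$ per vertex. Hence
\begin{equation}\label{c}
\xi^{n_\omega/2}|F''(0)|\le\Lambda^{L'}\eps^{L'-n_3/2}.
\end{equation}
We use \eqref{c} if $n_3\le L'/10$. Otherwise we use \eqref{b} and the first factor of \eqref{scal}.

In all three cases the terms with a given $j$ sum to at most $(\Lambda\delta_*)^L(\Lambda\xi^2\eps^c)^j$. Therefore $|\ee F(t)|\le(\Lambda\delta_*)^L$. Applying this to $F\bar F$ gives the same bound for $\|F(t)\|_{L^2}$.

\emph{Step 3: conclusion.} Suppose that the frames up to time $t$ are $(\delta_1,\theta_1,\log N)$-good with overwhelming probability. For an empty loop $F$, Lemma \ref{lem:ito}, \eqref{open} and \eqref{incr} give
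\begin{equation}\label{empty}
|F(t)|\le\theta+\xi^C(\theta_1^2+\delta_1^{1/2}+M^{-1}),
\end{equation}
both in $L^2$ and with overwhelming probability. With the values from (B1), this is at most $\eps^{b/5}$. Together with Step 2, this shows that (B2) also holds with better exponents. Both conditions hold at time zero with room to spare, and all quantities are continuous in time. Hence they hold on $[0,\tau]$.

The bound on closed diagrams now follows from Step 2 and \eqref{boost}. To obtain $\theta_*$, apply \eqref{empty} a bounded number of times with $\delta_1=\Lambda\xi\delta$, each time inserting the improved value of $\theta_1$.
\end{proof}

\subsection{Iteration}

We now assume that $H$ is $(E,m,D)$-regular. Let $b=\min(c(1/3),1/40)$, where $c(\cdot)$ is the exponent in Proposition \ref{prop:closure}. Put $\eta^{(j)}=\eps^{10}\xi^{-j}$ and $M_j=N\eta^{(j)}$. Let $J\le\log N$ be the last index with $M_J\ge\eps^{-1/20}$. Define
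\[
t_j=1-(\eta^{(j)}-\eta^{(J)})/\rho,\qquad I_j=\{E':|E'-E|\le(\eta^{(j)})^{1/4}\}.
\]
\emph{Level $j$} is the family of centered frames with $Y=H_{t_j}-E'$, $E'\in I_j$, and $\eta=\eta^{(j)}$. We say that a level has a property if, with overwhelming probability, all its frames do.

\emph{Passing between levels.} Condition on $H_{t_j}$. The flow \eqref{flow}, driven by the increments of $g$ after time $t_j$, takes $H_{t_j}-E'$ to $H_{t_{j+1}}-\phi(E')$, where
\[
\phi(E')=E'+\av{(H_{t_{j+1}}-H_{t_j})P}-(t_{j+1}-t_j)\Re m
\]
and $P$ belongs to the initial frame. With overwhelming probability $\phi$ is $N^C$-Lipschitz and moves points by at most $\Lambda(\eta^{(j)})^{1/2}$. Hence $\phi(I_j)\supset I_{j+1}$. We apply Proposition \ref{prop:step} on a net in $I_j$ of mesh $\exp(-(\log N)^4)$. Its conclusion then holds at every energy in $I_{j+1}$, with a negligible error, and Lemma \ref{lem:center} transfers it to level $j+1$.

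\emph{Level zero.} The matrix $H_{t_0}$ has the law of $\sqrt{t_0}H$, and $1-t_0=O(\eps^{10})$. Take $v=0$, and express each tadpole through single resolvents by Cauchy's formula. The normalization of a closed diagram with $L$ chords and $V$ nonempty loops is then $\eps^{10(L-V)}$. By Definition \ref{def:reg}(iii), applied to $F\bar F$, its $L^2$ norm is at most $(C\eps^5)^L$ for $L\le(\log N)^2$. By (ii), empty loops have $L^2$ norm at most $C\eps^{3/4}$.

By (i), each diagram extends holomorphically in the couplings to the ball of radius $1/\eps$ around any real point. There $\|R\|\le C$, so writing chords as Gaussian expectations bounds the diagram by $\eps^{-C|F|}$. Lemmas \ref{lem:gauss} and \ref{lem:center} show that level $0$ is $(\eps^4,\eps^{1/2},(\log N)^2)$-good. By \eqref{open} it is tame, and its $2$-loops are bounded by $\eps/2$.

\begin{prop}\label{prop:iter}
If $M_j\ge\eps^{-2}$, then level $j$ is tame and $(\eps^{0.94},\eps^{1/3},(\log N)^{3/2})$-good.
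\end{prop}
\begin{proof}
We show by induction that, in addition, empty loops are bounded by $\eps^{1/2}+j\eps^{0.4}$ and $2$-loops by $\eps/2+j\eps^{1.2}$. Assume the claims up to level $j$. Proposition \ref{prop:step}(b) gives the bound on empty loops at level $j+1$. It also shows that the frames during this step are $(\eps^{0.9},\eps^{1/3},\log N)$-good.

Let $F$ be a tadpole or the velocity. By Lemma \ref{lem:ito} and \eqref{open}, $\|\cL F\|\le\Lambda\eps^{0.45+1/3}$ and $\|\nabla F\|\le\Lambda\eps^{0.9}$. The right side of \eqref{incr} is thus at most $\eps^{0.77}$. During the step, the velocity therefore has norm at most $2\eps^{0.77}$ and tadpoles have norm at most $2\eps^{3/4}$. At its end, tadpoles have norm at most $\xi^{-1/2}\eps^{3/4}+\eps^{0.77}$.

Now let $F$ be a $2$-loop, open or closed, so that $\Delta=0$. By \eqref{mixed} and the bounds just proved, operation (0) contributes at most $\Lambda\eps^{3/2}$ to $\cL F$. By \eqref{open}, the other operations contribute at most $\Lambda\eps^{0.9+1/3}$, and $\|\nabla F\|\le\Lambda\eps^{1.35}$. So $F$ changes by at most $\eps^{1.21}$. Centering changes tadpoles by at most $\Lambda\eps^{0.77}$ and $2$-loops by at most $\Lambda\eps^{3/2}$. Hence level $j+1$ is tame, with the stated bound on $2$-loops.

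It remains to bound the general diagrams. Let $k=\lceil61/a\rceil$ and $j'=\max(0,j+1-k)$. By Proposition \ref{prop:closure}, level $j'$ is $(\eps^b,\eps^{1/3},(\log N)^2)$-good. If $j'=0$ we may replace $\eps^b$ by $\eps^{0.94}$. Apply Proposition \ref{prop:step}(c) and Lemma \ref{lem:center} to each step from $j'$ to $j+1$. Each step replaces $\delta$ by $\max(\xi^{-1/61}\delta,\eps^{0.94})$ and divides $S$ by a constant. At level $j+1$ we thus have $\delta=\eps^{0.94}$ and $S\ge(\log N)^{3/2}$.
\end{proof}

\subsection{The last scale}

\begin{prop}\label{prop:last}
Let $Y=H-E$, $\eta=\eta^{(J)}$, $R=R(\i\eta)$, $v_a=\av{A_aP}$ and $\nu^2=|v|^2+1/N$. Use the vertices $B_\alpha=\eta^{-1/2}(X_\alpha-\av{X_\alpha P})$ for the indices of both signs. Then the following hold with overwhelming probability.
\begin{enumerate}
\item[(i)] Empty loops are bounded by $\eps^{1/40}$, and closed diagrams with $L\in\{1,2\}$ chords by $\eps^{L/3}$.
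\item[(ii)] A loop with vertices $B(u_1),\dots,B(u_k)$, where the $u_i$ are unit vectors, is bounded by $\Lambda/M$ if $k=1$ and by $\Lambda/M^2$ if $2\le k\le4$.
\item[(iii)] With $|B|_*=M^{-1/2}\|RBR\|_\HS+|\tr BR^2|$, we have $|B(v)|_*\le\Lambda\xi^{-1/2}\nu/M$.
\end{enumerate}
\end{prop}
\begin{proof}
Only a bounded number of steps remain after Proposition \ref{prop:iter}. Up to the last level with $M_j\ge\eps^{-1/2}$ we use Proposition \ref{prop:step}(b) and Lemma \ref{lem:center}, which keep $\delta\le\eps^{0.93}$. From there on we freeze the vector $v^0$ of that level and use Proposition \ref{prop:step}(a). The net argument is applied once to this last stretch as a whole. All frames in the stretch are $(\eps^{0.4},\eps^{1/40},\log N)$-good. Lemma \ref{lem:center} gives (i).

Consider first these frames, with vertices $B^0_\alpha$. During the last step we have $\delta\le M^{-4}$. So \eqref{open} bounds loops with one vertex by $\Lambda/M$. View a $k$-loop, $2\le k\le4$, as an operator $Z$ from one leg to the others, and let $p=\lceil\log M\rceil$. Expand $\Tr(ZZ^*)^p$ into chords and reference chords. A term with $j$ chords has $V=2p$ and $V_0\le j+1$ in \eqref{euler}, so it is at most $\Lambda^pM^{2-4p}$. Hence $\|Z\|_{\mathrm{op}}\le\Lambda/M^2$. Expanding $B_\alpha=B^0_\alpha-\av{B^0_\alpha P}$ gives (ii).

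For (iii), let $u=v^0/|v^0|$, or any fixed unit vector if $v^0=0$. This vector is deterministic given the start of the last step. Let $M$ denote the value at the end of that step. A loop with the single vertex $B^0(u)$ starts at size $\Lambda/(\xi M)$. By the bounds just proved, the right side of \eqref{incr} for this loop is at most $\xi^C\eps^{1/40}/M$. Since $\Delta\ge-1/2$, the loop is bounded by $\Lambda\xi^{-1/2}/M$ throughout the step.

Next let $F=\tr(B^0(u)\Im R)^2=M^{-1}\|RB^0(u)R\|_\HS^2$. It starts at size $\Lambda/(\xi M)^2$. In $\cL F$, operation (0) gives products of two loops with the vertex $B^0(u)$. The other operations give at most $\Lambda\eps^{1/40}/M^2$. By \eqref{duh}, $\ee F(\tau)\le\Lambda/(\xi M^2)$. The proof of Lemma \ref{lem:apriori} also bounds the holomorphic extension of $M^{-1/2}RB^0(u)R$ by $\eps^{-C}$ in Hilbert--Schmidt norm. Lemma \ref{lem:gauss} thus gives $F(\tau)\le\Lambda/(\xi M^2)$ with overwhelming probability.

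Since $|1|_*\le C$, we conclude that $|B(u)|_*\le\Lambda\xi^{-1/2}/M$. Finally, $|v-v^0|\le\Lambda\eta^{1/2}/M=\Lambda(NM)^{-1/2}$. We bound $|B(v-v^0)|_*$ by (ii), and (iii) follows because $M\ge\xi$.
\end{proof}

\section{Loop equations at fixed energy}\label{sec:loop}

In this section we prove Theorem \ref{thm:gen}. We keep the notation of Proposition \ref{prop:last} and put $\lambda=N^{-1/2}$, $\tilde A_a=A_a-v_a$ and $G_*=R/\eta$. The letter $\varsigma$ denotes any quantity of the form $\Lambda\xi^{-1/2}$. Note that $\varsigma\to0$ and $\Lambda M^{-1/2}\le\varsigma$. For $w_1,\dots,w_p$ in a compact subset of $\cc\setminus\rr$ let
\[
z_j=\frac{w_j}{N_\beta\rho},\qquad G_j=(Y-z_j)^{-1},\qquad s(w_j)=\frac{\av{G_j}-\Re m}\rho,\qquad\Phi=\prod_{j=2}^ps(w_j).
\]
The function $s$ has the form required by Theorem \ref{thm:BH}, with $x_i=N_\beta\rho(\lambda_i-E)$. We have $\|G_j\|\le CN$ and $\av{|G_j|^2}\le CN\cR$. With $\zeta_j=(z_j-\i\eta)/\eta=O(1)$, the resolvent identity gives
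\begin{equation}\label{res}
\eta G_j=R+\zeta_jR^2+R(\zeta_j^2\eta G_j)R,\qquad
\eta^2G_j^2=R^2+R(2\zeta_j\eta G_j+\zeta_j^2\eta^2G_j^2)R .
\end{equation}

Define
\[
U_a=\av{\tilde A_a(G_1-G_*)},\qquad\varphi=\frac{v\cdot U}{\nu^2},\qquad U'=U-\varphi v,
\]
so that $v\cdot U'=\lambda^2\varphi$. All of these are functions of $Y$. Let $D_a$ and $\partial$ be the derivatives in the directions $\tilde A_a$ and $1$, and put $D_v=\sum_av_aD_a$. Then $\partial_{g_a}=D_a+v_a\partial$, where $g=g(1)$. Gaussian integration by parts yields
\begin{equation}\label{ibp}
\ee\sum_aD_a(U_a\Phi)=\ee\Big[(g\cdot U')\Phi+\sum_aD_a(\varphi v_a\Phi)-\lambda^2\partial(\varphi\Phi)+(\partial v\cdot U')\Phi\Big].
\end{equation}
Every term is bounded by $N^C(1+\|H\|)^C$. We may therefore estimate them on the event of Proposition \ref{prop:last}. We will use
\begin{equation}\label{dv}
D_{a'}v_a=-\frac{\Im\av{\tilde A_aG_*\tilde A_{a'}G_*}}{\Im\av{G_*}},\qquad\partial v_a=-\frac{\Im\av{\tilde A_aG_*^2}}{\Im\av{G_*}}.
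\end{equation}

\subsection{The main term}

The left side of \eqref{ibp} is built from the sums
\[
\sum_a\av{\tilde A_aG_1\tilde A_aG_1},\qquad\sum_a\av{\tilde A_aG_*\tilde A_aG_*},\qquad\sum_a\av{\tilde A_a(G_1-G_*)}\av{\tilde A_aG_j^2}.
\]
In each we replace $\sum_a\tilde A_a\otimes\tilde A_a$ by $\ee\,\tilde W\otimes\tilde W$, where $\tilde W=W-\av{WP}$. The error contains one chord. To bound it, insert \eqref{res}. The two matrices in parentheses there have Hilbert--Schmidt norms at most $CM^{3/2}$ and $CM^{5/2}$. Terms without these matrices are combinations of closed diagrams with one chord. Each other term is multilinear in them. The squared Euclidean norm of its coefficient tensor is computed by gluing it to its conjugate, and is a combination of mass $\Lambda$ of closed diagrams with two chords. By the Cauchy--Schwarz inequality and Proposition \ref{prop:last}(i), the error is at most $\Lambda\eps^{1/3}M^4=o(1)$.

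We evaluate the expectations by \eqref{wick}, using $\|P\|\le C/\eta$ and $\av P=1$. The terms containing $P$, and the terms $N^{-2}\av{G_*G_j^2}$ and $N^{-1}\av{G_*^2}$, are $O(M^{-1/2}\cR^2)$. Up to errors $o(1)\cR^2$, the three sums are therefore
\[
\av{G_1}^2+\frac\kappa N\av{G_1^2},\qquad m^2,\qquad\frac{1+|\kappa|}{N^2}\av{G_1G_j^2}.
\]
For the second sum the error is $o(1)$. By \eqref{dv}, $\sum_aD_av_a=-2\Re m+o(1)$. Hence
\begin{align*}
\sum_aD_aU_a&=-\av{G_1}^2-\frac\kappa N\av{G_1^2}+m^2+2\Re m\,(\av{G_1}-m)+o(1)\cR^2\\
&=-\rho^2\Big(s(w_1)^2+1+\frac{2-\beta}\beta s'(w_1)\Big)+o(1)\cR^2,\\
\sum_aU_aD_as(w_j)&=-\frac{2\rho^2}\beta\,\partial_{w_j}\frac{s(w_1)-s(w_j)}{w_1-w_j}+o(1)\cR^2 .
\end{align*}
Here we used $\kappa N_\beta/N=(2-\beta)/\beta$ and $(1+|\kappa|)N_\beta^2/N^2=2/\beta$. Thus the left side of \eqref{ibp} equals $-\rho^2$ times the left side of \eqref{BH}, up to $o(1)\ee\cR^{p+1}$.

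\subsection{The error terms}

Write $\tilde A(u)=\sum_au_a\tilde A_a$. By Proposition \ref{prop:last}(ii) and (iii), the quantity $\|R\tilde A(u)R\|_\HS+\eta^{-1}|\av{\tilde A(u)R^2}|$ is at most $\Lambda\lambda|u|$ for every $u$, and at most $\varsigma\lambda\nu$ for $u=v$. With \eqref{res} this gives
\[
|U|\le\Lambda\lambda\cR,\qquad|v\cdot U|\le\varsigma\lambda\nu\cR,\qquad|D_v\av{G_j}|=|\av{\tilde A(v)G_j^2}|\le\varsigma\nu\cR/\lambda .
\]
By \eqref{dv} and Proposition \ref{prop:last}(ii), $|D_vv|\le\varsigma\nu$ and $|\partial v|\le\varsigma/\lambda$. It follows that $|v\cdot\partial U|\le\varsigma\nu\cR/\lambda$.

We also claim that $|v\cdot D_vU|\le\varsigma\nu^2\cR$. The only new quantity is $\av{\tilde A(v)G_1\tilde A(v)G_1}$, into which we insert \eqref{res} twice. Terms without $G_1$ are at most $\Lambda\nu^2/M^2$. The term with two factors $G_1$ is at most $CN\|R\tilde A(v)R\|_\HS^2\le\varsigma\nu^2$. By Proposition \ref{prop:last}(ii) with $k=4$, the terms with one factor $G_1$ are at most
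\[
CM^{-1}\|G_1\|_\HS\max_{l=1,2}\|R\tilde A(v)R^l\tilde A(v)R\|_\HS\le\Lambda M^{-1/2}\nu^2\cR .
\]
This proves the claim.

Since $\nu\ge\max(\lambda,|v|)$, these bounds imply
\[
|\varphi|\le\varsigma\lambda\cR/\nu,\qquad|D_v\varphi|\le\varsigma\cR,\qquad\lambda^2|\partial\varphi|\le\varsigma\cR,\qquad|\partial v\cdot U'|\le\varsigma\cR .
\]
Moreover $\lambda^2|\partial\av{G_j}|\le C\cR$. So the last three terms in \eqref{ibp} are $o(1)\cR^p$. For the first term, note that $\av{YP}=O(\eta)$, $g\cdot v=E+\av{YP}$ and $\tilde A(g)=Y-\av{YP}$. Since $\av{Y(G_1-G_*)}=z_1\av{G_1}-\i\eta\av{G_*}$, we get $g\cdot U=O(\eta\cR)$. Hence $g\cdot U'=o(1)\cR$.

This proves \eqref{BH}, and Theorem \ref{thm:BH} gives convergence in distribution. For the correlation functions, take $w_1=\i$ in \eqref{BH}, and choose the other $w_j\in\{\pm\i\}$ so that $s(\i)^2\Phi=|s(\i)|^{2k}$. The derivatives in \eqref{BH} are then bounded by $\Im s(\i)=\sum_i(1+x_i^2)^{-1}$. We obtain $\ee|s(\i)|^{2k}\le C_k\ee\cR^{2k-1}+o(1)\ee\cR^{2k}$, so all moments of $\Im s(\i)$ are bounded. The number of points in a compact set therefore has bounded moments, and the correlation functions converge. This completes the proof of Theorem \ref{thm:gen}. \qed

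\section{Proof of main results}\label{sec:syk}

We verify Definition \ref{def:reg} for the SYK model, with a fixed $D\ge\max(D_0,10)$. Put
\[
\eta=\eps^{10},\qquad\fq=(n+1)\e^{-q^2/n}.
\]
By taking $C_0$ large in \eqref{range}, we make $\fq$ smaller than any given fixed power of $\eta$.

\subsection{Symmetry class}

The $\Psi_I$ with $|I|$ even, taken modulo complementation, form an orthonormal basis of the matrices on our sector. They satisfy $\Psi_I\Psi_J=(-1)^{|I\cap J|}\Psi_J\Psi_I$.

On the full space there is a unitary $\mathsf C$ with $\mathsf C\gamma_i^t\mathsf C^{-1}=\gamma_i$, by uniqueness of the irreducible representation of the Clifford algebra. The corresponding transposition multiplies $\Psi_I$ by $(-1)^{|I|/2}$ when $|I|$ is even. If $n\equiv2\pmod4$, it exchanges the two sectors, and we put $\kappa=0$. If $n\equiv0\pmod4$, it acts on our sector and fixes the $\Psi_I$ with $4\mid|I|$. The number of such sets is $N^2+N\cos(\pi n/4)$. As $\dim\cH=N(N+\kappa)/2$, we get $\kappa=\cos(\pi n/4)$. These are the classes in Theorem \ref{thm:syk}.

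Let $\mu$ be the uniform measure on sets of size $q$. Let $\mu_0$ be the uniform measure on the even sets with $\Psi_I\in\cH$. Then $\ee\,W\otimes W=(1+\kappa/N)\int\Psi_I\otimes\Psi_I\,\d\mu_0$. We apply Theorem \ref{thm:gen} to $(1+\kappa/N)^{1/2}H_{\mathrm{SYK}}$ at the energy $(1+\kappa/N)^{1/2}E$, with $m=m_{\mathrm{sc}}(E+\i0)$. A chord is then an integral against $(1+\kappa/N)(\mu-\mu_0)$. The factors $1+\kappa/N$ do not affect the estimates below, so we omit them and write $H=H_{\mathrm{SYK}}$.

\subsection{Weights of pairings}

\begin{lem}\label{lem:kernel}
Let $\sM$ be an invertible $k\times k$ matrix over $\mathbb F_2$. Let $I_1,\dots,I_k,J_1,\dots,J_k$ be independent, each with law $\mu$ or $\mu_0$. Then for all functions $f$ and $h$,
\[
\Big|\ee\,f(I_1,\dots,I_k)\,h(J_1,\dots,J_k)\prod_{i,j}(-1)^{\sM_{ij}|I_i\cap J_j|}\Big|\le\fq^k\|f\|_{L^2}\|h\|_{L^2}.
\]
\end{lem}
\begin{proof}
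Let $p=q/n$. The measures $\mu$ and $\mu_0$ are at most $n+1$ times the product Bernoulli measures with parameters $p$ and $1/2$. Passing to these measures costs a factor $(n+1)^k$ in the norm of the bilinear form. The form then becomes a tensor product over the $n$ sites.

At one site, each bit is uniform with probability at least $2p$, and is zero otherwise. Condition on the sets $S$ and $T$ of rows and columns whose bits are uniform. By Parseval's identity, the conditional form has norm $2^{-\rank(\sM_{ST})/2}$. The rows in $S$ are linearly independent, so some $|S|$ columns are independent on them. Hence $\rank\sM_{ST}$ stochastically dominates a binomial variable with parameters $k$ and $4p^2$. By the Cauchy--Schwarz inequality, the form at one site has norm at most $(\ee\,2^{-\rank\sM_{ST}})^{1/2}\le\e^{-p^2k}$.
\end{proof}

For unit vectors $x\in\cc^N$ and $u\in\rr^K$ we have $\|\sum_Iu_I\Psi_Ix\|^2=\sum_{I,J}(-1)^{|I\cap J|}(u_J\Psi_Jx)^*(u_I\Psi_Ix)$. The case $k=1$ of the lemma bounds this by $K\fq$, which proves Definition \ref{def:reg}(i). This is an instance of the Lov\'asz theta bound of \cite{HO}.

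Now consider $V$ nonempty cycles of positions and a pairing $\pi$ of all the positions. Assign to each pair an independent set $I$ with law $\mu$ or $\mu_0$, and place $\Psi_I$ at both of its positions. The \emph{weight} $\Omega(\pi)$ is the expectation of the product of the normalized traces around the cycles. A \emph{link} joins two cyclically consecutive positions. It is \emph{short} if these two positions form a pair. It is \emph{regular} if they belong to different pairs and their partners are also joined by a link. A link which is not regular is a \emph{break}. Let $\mathfrak b(\pi)$ be the number of breaks.

\begin{lem}\label{lem:weight}
There is an absolute constant $c>0$ such that $|\Omega(\pi)|\le\fq^{c(\mathfrak b(\pi)+V)}$ whenever each cycle has at most one short link.
\end{lem}
\begin{proof}
The weight factorizes over connected components, so we assume that $\pi$ connects the cycles. A trace vanishes unless the symmetric difference of the sets on its cycle is empty or full. Fix the sets outside a spanning tree of pairs. Working inward from the leaves, these constraints determine each set on the tree up to complementation. The atoms of $\mu$ and $\mu_0$ are at most $\fq/2$, so
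\begin{equation}\label{tree}
|\Omega(\pi)|\le\fq^{V-1}.
\end{equation}

Next, concatenate the cycles into a single cycle with $2l$ positions. Let $\sM$ be its $l\times l$ crossing matrix over $\mathbb F_2$. The product of traces equals $\prod_{i<j}(-1)^{\sM_{ij}|I_i\cap I_j|}$ times the indicator of the constraints. This indicator is an average of products of characters of the individual sets $I_i$. Let $k$ be the largest size of an invertible submatrix $\sM_{ST}$ with $S\cap T=\emptyset$. Fixing the characters and the sets outside $S\cup T$, we obtain $|\Omega(\pi)|\le\fq^k$ from Lemma \ref{lem:kernel}.

We bound $k$ from below. By maximality, $\sM_{ij}=\sM_{iT}\sM_{ST}^{-1}\sM_{Sj}$ for distinct $i,j\notin S\cup T$. Hence there is a diagonal matrix $\mathsf D$ with $\rank(\sM+\mathsf D)\le5k$. Attach to a disc one band for each pair, twisted if $\mathsf D_{ii}=1$. Then $\sM+\mathsf D$ is the mod $2$ intersection form of this surface. Its radical is spanned by the $f$ boundary circles and has dimension $f-1$; this is the circuit-nullity formula, see \cite{Tra}. A break which is not short lies on a circle with at least three links, and a regular link lies on one with at least two. After concatenation there are at most $2V$ short links and at least $\mathfrak b(\pi)-3V$ breaks. Therefore $f\le l-\mathfrak b(\pi)/6+3V$, and so $k\ge\mathfrak b(\pi)/30-V$.

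If $V=1$ then also $k\ge1$, since a noncrossing pairing has at least two short links. Combining these bounds with \eqref{tree} proves the lemma.
\end{proof}

For given cycle lengths, $\pi$ is determined by its breaks and by the partners of the first two positions in each run between breaks. A cycle without breaks counts as one run. If there are at most $2\eta^{-3}$ positions, it follows that
\begin{equation}\label{count}
\#\{\pi:\mathfrak b(\pi)=\mathfrak b\}\le\eta^{-10(\mathfrak b+V)} .
\end{equation}

\begin{lem}\label{lem:gap}
Let $\sharp$ be the identity or the ordinary transposition. Then
\[
\Big\|\int\Psi_I\otimes\Psi_I^\sharp\,\d(\mu-\mu_0)\Big(\int\Psi_I\otimes\Psi_I^\sharp\,\d\mu\Big)^k\Big\|\le2(1-q/n)^k .
\]
\end{lem}
\begin{proof}
The map $Z\mapsto\int\Psi_IZ\Psi_I\,\d\mu$ has eigenvectors $\Psi_J$ with eigenvalues $\int(-1)^{|I\cap J|}\d\mu$. If $J$ is neither empty nor full, pick $i\in J$ and $j\notin J$. Exchanging $i$ and $j$ reverses the sign whenever $I$ contains exactly one of them. This event has probability at least $q/n$, so the eigenvalue has modulus at most $1-q/n$. The remaining eigenvector is the identity, which is annihilated by $\mu-\mu_0$.

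For the map $Z\mapsto\int\Psi_IZ\Psi_I^t\,\d\mu$, substitute $Z=Z'\mathsf C$. If $\kappa\ne0$ this gives the previous map. If $\kappa=0$ it gives the same formula on operators between the two sectors, whose eigenvectors are the $\Psi_J$ with $|J|$ odd.
\end{proof}

\subsection{Proof of Theorem \ref{thm:syk}}

Let $\mathsf U_0=1$, $\mathsf U_1=x$ and $\mathsf U_{k+1}=x\mathsf U_k-\mathsf U_{k-1}$ be the Chebyshev polynomials. Then $\mathsf U_k(x)=\sum(-1)^jx^{k-2j}$, summed over all choices of $j$ disjoint adjacent pairs among $k$ letters. Since $\Psi_I^2=1$, inclusion and exclusion gives the following rule. In Wick's formula, a factor $\mathsf U_k(H)$ may be replaced by $H^k$, provided we omit the pairings that pair two adjacent letters of this factor.

In $\av{\mathsf U_k(H)}$ only the link that closes the cycle can then be short. Lemma \ref{lem:weight} and \eqref{count} give
\begin{equation}\label{U}
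|\ee\av{\mathsf U_k(H)}|+\ee\av{\mathsf U_k(H)}^2\le\eta^{10},\qquad1\le k\le\eta^{-3}.
\end{equation}
Put $y=-m_{\mathrm{sc}}(z)$ and $l=\lfloor\eta^{-2}\rfloor$. The recurrence gives
\begin{equation}\label{cheb}
G(z)=-y\sum_{k<l}y^k\mathsf U_k(H)+y^lG(z)\big(\mathsf U_l(H)-y\mathsf U_{l-1}(H)\big).
\end{equation}
In our domain $|y|\le1-c\eta$. The polynomial $\mathsf U_k^{2p}$ is a combination of the $\mathsf U_j$ with nonnegative coefficients, whose sum is at most $(k+1)^{2p}$. By \eqref{U}, $\ee\|\mathsf U_k(H)\|^{2p}\le N(k+1)^{2p}$ for $k\le l$ and $p\le n^2$. The last term of \eqref{cheb} therefore has $L^{2p}$ norm at most $\e^{-c/\eta}$. By H\"older's inequality we may discard it in Definition \ref{def:reg}(ii) and (iii). Condition (ii) now follows from \eqref{U} and $|m_{\mathrm{sc}}(z)-m|\le C\eps$.

For (iii), expand the $2L$ resolvents by \eqref{cheb} and apply Wick's formula. We obtain a sum, with coefficients of modulus at most one, over degrees $k_1,\dots,k_{2L}<l$ and pairings $\pi$. The $L$ given pairs carry the measure $\mu-\mu_0$, and the others carry $\mu$. A short link can only come from a given pair, and then the term vanishes because $\mu-\mu_0$ has total mass zero. By Lemma \ref{lem:weight}, every term is at most $2^L\fq^{c(\mathfrak b(\pi)+V)}$.

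Call a resolvent \emph{clean} if all the links between its two neighboring vertices are regular. At most $\mathfrak b(\pi)$ resolvents are not clean. These resolvents and their degrees can be chosen in at most $\eta^{-3\mathfrak b(\pi)}$ ways.

Suppose that a clean resolvent has degree $k>n^{10}$. Its letters are paired, in the same or the reversed order, with the letters of a resolvent. This is a different resolvent, since otherwise there would be a fixed point or a short link. The preceding vertex is paired with the corresponding neighbor of that resolvent. Summing these $k+1$ pairs first produces the operator of Lemma \ref{lem:gap}. Expanding it in the basis $\Psi_I\otimes\Psi_J^\sharp$ bounds the term by $2^LN^4(1-q/n)^k\le\e^{-n^8}$. For such terms we use the geometric mean of our two bounds.

By \eqref{count}, the whole sum is at most
\[
2^L\Big((n^{10}+1)^{2L}+\eta^{-4L}\e^{-n^8/2}\Big)\sum_{\mathfrak b\ge0}\big(\eta^{-13}\fq^{c/2}\big)^{\mathfrak b+V}\le n^{21L}\eta^V .
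\]
This is much smaller than $\eps^{10V-5L}$, so (iii) holds. As $\Im m=\pi\rho_{\mathrm{sc}}(E)$, Theorem \ref{thm:syk} follows from Theorem \ref{thm:gen}. \qed

\subsection{Proof of Theorem \ref{thm:spin}}

Take $\mathsf C=\sigma_y^{\otimes n}$. Then $\kappa=(-1)^n$, and $\cH$ is spanned by the Pauli strings of even weight. Let $\mu_0$ be uniform on these strings and $\mu$ uniform on those of weight $q$. The commutation sign of two strings replaces $(-1)^{|I\cap J|}$, and it is again a product over the sites. There are three changes to the preceding proof.

In Lemma \ref{lem:kernel}, the factor at a site is uniform on the four Pauli matrices with probability at least $4p/3$, and is the identity otherwise. The lemma then holds with $\fq=(n+1)\e^{-4q^2/(9n)}$. In Lemma \ref{lem:weight}, the constraint on a cycle is that the product of its strings is a scalar. In Lemma \ref{lem:gap}, the support of a $\mu$-distributed string meets that of a given non-identity string with probability at least $q/n$. Given such a support, the commutation sign has mean of modulus at most $1/3$. The lemma therefore holds with $1-2q/(3n)$ in place of $1-q/n$. The rest of the proof is unchanged. \qed

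\appendix
\section{A Gaussian tail estimate}\label{app}

The next lemma turns a bound of constant probability into one of overwhelming probability. Related dimension-free estimates for analytic functions appear in \cite{NSV}.

\begin{lem}\label{lem:gauss}
Let $\gamma$ be the standard Gaussian measure on $\rr^K$, and let $f$ be a measurable map from $\rr^K$ to a finite-dimensional complex normed space. Let $r_1\ge1$ and $r_2\ge40r_1$. Suppose that $\|f\|\le A_1$ on a set $\mathcal B$ with $\gamma(\mathcal B)\ge3/4$. Suppose also that $f$ extends holomorphically, with norm at most $A_2$, to the complex ball of radius $r_2$ around each point of $\mathcal B$. Then for every $k\ge1$,
\[
\gamma\big(\|f\|>A_1(Cr_1^2)^k+A_2(Cr_1/r_2)^k\big)\le\e^{-r_1^2},
\]
where $C$ is an absolute constant.
\end{lem}
\begin{proof}
Suppose that the set $\mathcal A$ on the left has larger measure. Then $\gamma(\cdot\,|\mathcal A)$ has relative entropy at most $r_1^2$ with respect to $\gamma$. Let $(x_0,x_1)$ be an optimal quadratic coupling of $\gamma(\cdot\,|\mathcal A)$ and $\gamma$, and put $x_s=(1-s)x_0+sx_1$. Talagrand's inequality \cite{Tal} gives $\ee|x_1-x_0|^2\le2r_1^2$. By displacement convexity \cite{McC}, the law of $x_s$ has relative entropy at most $(1-s)r_1^2$.

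Let $h=1/(50r_1^2)$. Pinsker's inequality gives $\pp(x_s\in\mathcal B)\ge0.65$ for $s\in[1-h,1]$. Hence there is a realization with $x_0\in\mathcal A$ and $|x_1-x_0|\le10r_1$ for which $\{s\in[0,1]:x_s\in\mathcal B\}$ has measure at least $h/4$. Choose $s_1<\dots<s_k$ in this set with gaps at least $h/(8k)$.

The function $s\mapsto f(x_s)$ is holomorphic and bounded by $A_2$ on the disc of radius $r_2/(10r_1)$ around $s_1$. Its Lagrange interpolation polynomial at the points $s_i$ has norm at most $A_1(16k/h)^{k-1}/(k-1)!\le A_1(Cr_1^2)^k$ at $s=0$. By Hermite's contour formula, the interpolation error at $s=0$ is at most $A_2(Cr_1/r_2)^k$. This contradicts $x_0\in\mathcal A$.
\end{proof}

\end{document}
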